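\documentclass[oneside]{amsart}
\usepackage{amssymb}

\newtheorem{dummy}{dummy}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{prop}[dummy]{Proposition}
\newtheorem{cor}{Corollary}[dummy]
\numberwithin{equation}{section}

\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}{\bfseries Property (T) and the Unitary Cohomology of\\
Higher Dimensional Thompson Groups}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\tableofcontents

\section{Introduction}

For each $n\ge1$ there is a group $nV$ of homeomorphisms of the $n$th power of
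the Cantor set. The group $1V$ is Thompson's group $V$, and the others were
introduced by Brin \cite{brin}. He proved that $2V$ is finitely generated and
simple, and that it is isomorphic neither to $V$ nor to any of the simple groups
$V^+_{k,r}$ and $T^s_{k,r}$ of Higman and Brown. It is now known that every $nV$
is simple \cite{brin2} and of type $F_\infty$ \cite{fmwz}, that $nV\cong mV$ only
if $n=m$ \cite{bl}, and that $nV$ does not embed in $mV$ when $n>m$ \cite{mb}.
These groups were told apart through their dynamics on the Cantor set.

Unitary representations give another way to tell them apart. The group $V$ has
the Haagerup property \cite{farley}, while Sauer and Schesler \cite{ss} recently
proved that $nV$ has Kazhdan's property (T) for all sufficiently large $n$. Their
theorem names no particular $n$, and they ask whether $2V$ has property (T). We
show that it does, and that \emph{$nV$ has property (T) if and only if $n\ge2$}
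(Theorem \ref{ThmT}).

Property (T) is the vanishing of first cohomology with unitary coefficients. We
go on to compute the cohomology in every degree and for every unitary
representation (Theorems \ref{ThmHom} and \ref{ThmCohom}). \emph{For $n\ge2$,
some unitary representation of $nV$ has non-zero cohomology in degree $k$ if and
only if $n$ divides $k$.} In the language of Bader and Sauer \cite{bs}, a group
has property $[T_k]$ if its unitary cohomology vanishes in degrees $1,\dots,k$.
Thus $nV$ has $[T_{n-1}]$ and not $[T_n]$, and the dimension $n$ can be read from
the unitary representations.

The proofs apply to the twisted Brin--Thompson groups of Belk and Zaremsky
\cite{bz}. Those that are finitely generated and have at least two coordinates
have property (T). By using infinitely many coordinates we obtain \emph{an
infinite simple group of type $F_\infty$ that has $[T_k]$ for all $k$}. The
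closest earlier examples that we know are Marchionna's finitely presented simple
groups with $[T_k]$ for some $2\le k\le7$ \cite{march}.

Our proof of property (T) starts with Nitsche's method \cite{nitsche} of taking a
limit of harmonic cocycles along a sequence of groups with growing symmetry. This
is also the starting point of \cite{ss}, where the sequence consists of the
groups $nV$. We keep $n$ fixed and increase the number of copies of the Cantor
cube. All groups in our sequence are then isomorphic, so a statement about large
members of the sequence is a statement about $nV$. The limit cocycle is shown to
vanish by a computation that needs only two coordinates. Other borrowed ideas are
credited where they are used.

\section{Defining the groups}\label{DefSec}

Maps act on the left. We write $\N=\{1,2,\dots\}$ and $[j]=\{1,\dots,j\}$.
Hilbert spaces are complex. Group homology and cohomology are the ordinary
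algebraic ones, with no closures taken.

\subsection{Bricks and admissible maps}

Let $C=\{0,1\}^\N$. Fix a countable set $S$ \emph{with at least two elements} and
a countable group $\Gamma$ of permutations of $S$, and put $K=C^S$.

Let $w$ assign a finite binary word to each $s\in S$, with all but finitely many
of the words empty. The map $\lambda_w:K\to K$ places $w(s)$ in front of
coordinate $s$, and its image is called a \emph{brick}. We write
$\lambda_{s,\eps}$ for the map that places the single letter $\eps\in\{0,1\}$ in
front of coordinate $s$. The group $\Gamma$ acts on $K$ by permuting coordinates,
so that $\gamma\lambda_{s,\eps}=\lambda_{\gamma s,\eps}\gamma$.

Let $Y=K\times\N$, and let $Y_I=K\times I$ for $I\subseteq\N$. An injection from a
compact open subset of $Y$ into $Y$ is \emph{admissible} if it is locally of the
form
\[
(\lambda_u\kappa,\,i)\longmapsto(\lambda_w\gamma\kappa,\,i'),\qquad \kappa\in K,
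\]
with $\gamma\in\Gamma$. For a clopen set $U\subseteq Y$, let $G(U)$ be the group
of admissible self homeomorphisms of compact open subsets of $U$, each extended
to $Y$ by the identity.

We put $X=Y_{\{1\}}$, which we identify with $K$, and $G=G(X)$. This is the
twisted Brin--Thompson group $SV_\Gamma$. If $S$ has $n$ elements and $\Gamma$ is
trivial, then $G=nV$. A reader interested only in $nV$ can omit $\Gamma$
throughout.

\subsection{Moving sets}

\begin{lemma}\label{Move}
Let $A$ and $B$ be non-empty compact open subsets of $Y$.
\begin{enumerate}
\item[(a)] There is an admissible homeomorphism $A\to B$. In particular
$G(A)\cong G$.
\item[(b)] If $A$ and $B$ are proper subsets of a clopen set $U$, then every
admissible homeomorphism $A\to B$ extends to an element of $G(U)$.
\item[(c)] If $A$ meets $B$, then $G(A)$ and $G(B)$ generate $G(A\cup B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
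Both sets are finite disjoint unions of bricks, and by halving bricks we can make
the numbers of bricks equal. This gives (a). For (b), take a compact open
$U_0\subseteq U$ that properly contains both $A$ and $B$, and apply (a) to $U_0-A$
and $U_0-B$.

For (c), we may assume that $D=A-B$ is not empty. Let $g\in G(A\cup B)$. The set
$g(D)$ is a proper subset of $A\cup B$. We use (a) and (b) three times. After
multiplying $g$ on the left by an element of $G(A)$, we may assume that $g(D)$
does not contain $B$. After multiplying by an element of $G(B)$, we may assume
that $g(D)$ is a proper subset of $A$. After multiplying by an element of $G(A)$,
we may assume that $g$ is the identity on $D$. Now $g\in G(B)$.
\end{proof}

\subsection{Results that we quote}

The group $G$ is simple, and it is finitely generated if and only if $\Gamma$ is
finitely generated and has finitely many orbits in $S$ \cite{bz}. It is
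\emph{acyclic}, meaning that $H_k(G,\Z)=0$ for $k\ge1$. This is due to Li
\cite{li} for $nV$ and to Palmer and Wu \cite[Theorem C]{pw} in general. The
groups $nV$ are of type $F_\infty$ \cite{fmwz}. So is $SV_F$, where Thompson's
group $F$ acts on the set $S$ of dyadic rationals in $(0,1)$
\cite[Corollary E]{bz}.

\section{Projections onto fixed vectors}\label{ProjSec}

In this section $U$ is either $X$ or $Y$, and $\pi$ is a unitary representation
of $G(U)$ on a Hilbert space $\cH$. If $R\subseteq U$ is clopen and $U-R$ is
compact, let $p_R$ be the orthogonal projection onto the vectors fixed by $G(R)$.
Then $\pi(g)p_R\pi(g)^{-1}=p_{gR}$, and $p_{R'}\le p_R$ when $R\subseteq R'$.

\subsection{The projections commute}

The next proof is an averaging argument of the kind familiar from de Finetti's
theorem.

\begin{lemma}\label{Commute}
If $R$ meets $R'$, then $p_Rp_{R'}=p_{R\cup R'}$. All the projections $p_R$
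commute.
\end{lemma}

\begin{proof}
If $R$ and $R'$ are disjoint, then $G(R)$ and $G(R')$ commute and so do the
projections. Hence the first claim implies the second.

Suppose that $R$ meets $R'$. Put $Q=R\cup R'$ and $D=Q-R'$. The set $D$ is a
compact proper subset of $R$, and we may assume that it is not empty. Let $\xi$
be fixed by $G(R')$. We must show that $p_R\xi=p_Q\xi$.

If $e:D\to Q$ is admissible and not onto, extend it to $g\in G(Q)$ and put
$\xi_e=\pi(g)\xi$. Two extensions differ by an element of $G(R')$, so $\xi_e$
depends only on $e$. By Lemma \ref{Move}(b), the number
$c=\langle\xi_e,\xi_{e'}\rangle$ is the same for all pairs $e,e'$ whose images
are disjoint and do not cover $Q$.

Consider a sequence $e_1,e_2,\dots$ whose images are disjoint, miss a point
$z\in Q$, and converge to $z$. The averages
$\eta_m=\frac1m\sum_{i\le m}\xi_{e_i}$ satisfy
\[
\langle\eta_m,\eta_l\rangle=c+\frac{\|\xi\|^2-c}{\max(m,l)},
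\]
so they converge to a vector $\eta$ with $\|\eta\|^2=c$. A sequence that
converges to a different point is eventually disjoint from this one. Its limit
$\eta'$ therefore has $\langle\eta,\eta'\rangle=c$, and $\eta'=\eta$. Two
sequences that converge to the same point can be compared with a third. Thus
$\eta$ does not depend on the sequence, and so it is fixed by $G(Q)$. Since
$p_Q\xi_e=p_Q\xi$ for all $e$, we have $\eta=p_Q\xi$.

Now choose the images to be proper subsets of $R$. The extensions can then be
taken in $G(R)$, so that $p_R\xi_{e_i}=p_R\xi$. Hence
$p_R\xi=p_R\eta=p_Q\xi$.
\end{proof}

Let $\cB$ be the Boolean algebra of projections generated by the $p_R$, and let
$\Omega$ be its Stone space. We view elements of $\cB$ as continuous functions
$\Omega\to\{0,1\}$. A set $R$ is \emph{good} at $\omega\in\Omega$ if
$p_R(\omega)=1$, and \emph{bad} otherwise. At each $\omega$ we have two rules:
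subsets of good sets are good, and the union of two good sets that meet is good.

\subsection{Vectors that depend on several sets}

Let $\bA=(A_1,\dots,A_j)$ be a tuple of disjoint compact open subsets of $U$ for
which $R(\bA)=U-\bigcup A_a$ is not empty. Define
\[
q_\bA=p_{R(\bA)}\prod_{a=1}^j\bigl(1-p_{R(\bA)\cup A_a}\bigr).
\]
This is zero if some $A_a$ is empty. Inclusions and intersections of tuples are
taken entry by entry.

\begin{lemma}\label{Meet}
If $\bA'$ and $\bA''$ are contained in $\bA$, then
$q_{\bA'}q_{\bA''}=q_{\bA'\cap\bA''}$. In particular $q_{\bA'}\le q_\bA$.
\end{lemma}

\begin{proof}
Fix $\omega$ and put $\bB=\bA'\cap\bA''$. The sets $R(\bA')$ and $R(\bA'')$ meet,
and their union is $R(\bB)$. So $R(\bB)$ is good if and only if both of them are.
Assume that this is the case. The set $R(\bB)\cup B_a$ is the union of $R(\bB)$
and $R(\bA')\cup A'_a$, and these two sets meet. So $R(\bB)\cup B_a$ is good if
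and only if $R(\bA')\cup A_a'$ is good. The same holds for $\bA''$.
\end{proof}

\subsection{Halving operators}\label{HalfSec}

For $j\ge1$, let $E_j$ be the set of admissible maps $e:Y_{[j]}\to U$ that are
not onto. The group $G(U)$ acts transitively on $E_j$. The stabilizer of $e$ is
$G(R(e))$, where $R(e)$ is the complement of the image of $e$. Let $q_e$ be the
projection attached to the tuple $(e(Y_{\{a\}}))_{a\in[j]}$, and let
$\cH_e=q_e\cH$. The stabilizer of $e$ acts trivially on $\cH_e$.

For $x=(a,s)\in[j]\times S$, let $\lambda_{x,\eps}:Y_{[j]}\to Y_{[j]}$ be
$\lambda_{s,\eps}$ on copy $a$ of $K$ and the identity on the other copies. Fix
$e\in E_j$ and put $W=\cH_e$. Choose $g$ with $ge=e\lambda_{x,\eps}$. The
restriction $T_{x,\eps}$ of $\pi(g)$ to $W$ does not depend on $g$. It is an
isometry of $W$ onto $\cH_{e\lambda_{x,\eps}}$, which lies in $W$ by Lemma
\ref{Meet}. We define an operator on $W$ by
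\[
T_x=T_{x,0}+T_{x,1}.
\]

\begin{lemma}\label{Doubly}
We have $T_x^*T_x=2$. If $x\ne y$, then $T_x$ commutes with $T_y$ and $T_y^*$.
\end{lemma}

\begin{proof}
The ranges of $T_{x,0}$ and $T_{x,1}$ are orthogonal by Lemma \ref{Meet}, which
gives the first claim.

Let $T$ and $T'$ be the isometries that come from $\lambda=\lambda_{x,\eps}$ and
$\lambda'=\lambda_{y,\eps'}$ by way of elements $g$ and $g'$. Since
$gg'e=e\lambda\lambda'=e\lambda'\lambda=g'ge$, we have $TT'=T'T$. By Lemma
\ref{Meet},
\[
\pi(g)q_{e\lambda'}=q_{e\lambda\lambda'}\pi(g)=q_{e\lambda'}q_{e\lambda}\pi(g).
\]
Restricted to $W$, this says that $T$ commutes with $T'T'^*$. Therefore
\[
T'^*T=T'^*(T'T'^*)T=T'^*TT'T'^*=T'^*T'TT'^*=TT'^*.\qedhere
\]
\end{proof}

Let $(D_x)_{x\in I}$ be commuting operators on a vector space $L$. By their
\emph{Koszul complex} we mean $\Lambda^*(\C^{(I)})\otimes L$, with the usual
differential built from the operators $1-D_x$. Its homology is
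$\mathrm{Tor}_*(\C,L)$ over the polynomial ring in the $D_x$, where each $D_x$
acts on $\C$ as $1$. Inverting the $D_x$ does not change this. So it is also the
homology of the free abelian group $\Z^{(I)}$ with coefficients in the
localization $L[D^{-1}]$.

\begin{cor}\label{Koszul}
Each $1-T_x$ is injective, and the following hold.
\begin{enumerate}
\item[(a)] If vectors $\beta_x\in W$ satisfy $(1-T_x)\beta_y=(1-T_y)\beta_x$ for
all $x,y$, then there is a $\xi\in W$ with $\beta_x=(1-T_x)\xi$ for all $x$.
\item[(b)] If $S$ is infinite, the Koszul complex of the $T_x^*$ on $W$ has no
homology. If $S$ has $n$ elements, it has homology only in degree $nj$. That
homology is $\Lambda^{nj}(\C^{[j]\times S})\otimes\bigcap_x\ker(1-T_x^*)$.
\end{enumerate}
\end{cor}

\begin{proof}
We have $\|(1-T_x)\xi\|\ge(\sqrt2-1)\|\xi\|$. So $1-T_x$ has the left inverse
\[
\Theta_x=\bigl((1-T_x^*)(1-T_x)\bigr)^{-1}(1-T_x^*),
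\]
and $\Theta_x$ commutes with $T_y$ and $T_y^*$ for $y\ne x$.

For (a), fix $x$ and put $\xi=\Theta_x\beta_x$. For $y\ne x$ we get
\[
(1-T_y)\xi=\Theta_x(1-T_y)\beta_x=\Theta_x(1-T_x)\beta_y=\beta_y.
\]
There is at least one such $y$ because $|S|\ge2$. Then
$(1-T_y)(1-T_x)\xi=(1-T_x)\beta_y=(1-T_y)\beta_x$, and we cancel $1-T_y$.

For (b), note that $\Theta_x^*$ is a right inverse of $1-T_x^*$ that commutes with
the other $T_y^*$. So $1-T_x^*$ maps $\bigcap_{y\in I}\ker(1-T_y^*)$ onto itself
when $x\notin I$. Adjoining an operator to a Koszul complex forms a mapping cone.
By induction, the complex for a finite set $I$ of indices has homology only in
degree $|I|$, where it is the common kernel. The infinite case follows by taking
a direct limit.
\end{proof}

\section{Property (T)}\label{TSec}

This section is devoted to the first of our theorems.

\begin{thm}\label{ThmT}
If $G$ is finitely generated, then it has property (T). In particular, $nV$ has
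property (T) if and only if $n\ge2$.
\end{thm}

The group $V$ is excluded by \cite{farley}, so only the first sentence needs
proof.

\subsection{Strategy}

Write $G_I=G(Y_I)$, $G_N=G_{[N]}$ and $G_\infty=G(Y)$. Permutations of $\N$ with
finite support are elements of $G_\infty$. Each $G_N$ is isomorphic to $G$. If
$G$ does not have property (T), then each $G_N$ has a non-zero harmonic cocycle,
and a limit of these is additive over disjoint copies of $K$. Such a cocycle is
determined by one vector for each coordinate. The two ways to cut a square into
quarters give the hypothesis of Corollary \ref{Koszul}(a), and its conclusion is
incompatible with harmonicity.

\subsection{Harmonic cocycles}

A \emph{cocycle} for a unitary representation $\pi$ is a map $b$ with
$b(gh)=b(g)+\pi(g)b(h)$. Let $\Sigma$ be a finite family of group elements that is
closed under inversion, and put $d=\sum_{g\in\Sigma}b(g)$. From
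$\pi(g^{-1})b(g)=-b(g^{-1})$ we get
\begin{equation}\label{Parts}
\sum_{g\in\Sigma}\langle b(g),\xi-\pi(g)\xi\rangle=2\langle d,\xi\rangle.
\end{equation}

Let $\Sigma'$ be a second such family, with sum $d'$, whose elements commute with
those of $\Sigma$. For $g\in\Sigma$ and $h\in\Sigma'$ we have
$(1-\pi(h))b(g)=(1-\pi(g))b(h)$. Apply \eqref{Parts} first to the cocycle
$g\mapsto(1-\pi(h))b(g)$ of $\langle\Sigma\rangle$, and then to $b$ on $\Sigma'$.
This gives
\begin{equation}\label{Opp}
\sum_{g\in\Sigma}\sum_{h\in\Sigma'}\|(1-\pi(h))b(g)\|^2=4\langle d,d'\rangle.
\end{equation}

A finitely generated group without property (T) has a unitary representation with
non-zero reduced first cohomology \cite{shalom}. If $\Sigma$ generates the group,
then by \eqref{Parts} the cocycles orthogonal to the coboundaries are those with
$d=0$. These are called \emph{harmonic}, and so there is a non-zero harmonic
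cocycle.

\subsection{The limit}

Assume for the rest of the section that $G$ is finitely generated and does not
have property (T). Choose a finite generating set $\Sigma$ of $G_2$ that is closed
under inversion and under conjugation by the transposition $(1\,2)$. For each pair
$I\subset\N$, let $\Sigma_I$ be the copy of $\Sigma$ in $G_I$. By Lemma
\ref{Move}(c), the $\Sigma_I$ with $I\subseteq J$ generate $G_J$ whenever
$|J|\ge2$.

Given a unitary representation of $G_\infty$ and a finite $I\subset\N$, put
$P_I=p_{Y-Y_I}$ and $\cH_I=P_I\cH$. Lemma \ref{Commute} gives
\[
P_IP_J=P_{I\cap J}.
\]
The following is an adaptation of \cite[Lemma 2]{nitsche} and of the locality
lemma of \cite{ss}.

\begin{prop}\label{Limit}
There are a unitary representation $\pi$ of $G_\infty$ with $P_\emptyset=0$ and a
cocycle $b$ for $\pi$ with these properties.
\begin{enumerate}
\item[(a)] The cocycle vanishes on permutations, and
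$\sum_{g\in\Sigma}\|b(g)\|^2=1$.
\item[(b)] If $I$ is finite and $|I|\ge2$, then $b(G_I)\subseteq\cH_I$.
\item[(c)] The vector $\sum_{g\in\Sigma}b(g)$ is orthogonal to $\cH_{\{1\}}$ and
$\cH_{\{2\}}$.
\end{enumerate}
\end{prop}

\begin{proof}
For $N\ge4$, let $b_N$ be a non-zero cocycle for a representation $\pi_N$ of
$G_N$ that is harmonic for the family $\bigsqcup_{I\subset[N]}\Sigma_I$. Summing
over this family and using \eqref{Parts}, we have
\[
\sum\|\pi_N(g)\xi+b_N(g)-\xi\|^2=\sum\|b_N(g)\|^2+\sum\|\pi_N(g)\xi-\xi\|^2
\]
for all $\xi$. Take $\xi=b_N(\sigma)$ with $\sigma\in\Sym(N)$. The left side is
then $\sum\|b_N(\sigma^{-1}g\sigma)\|^2=\sum\|b_N(g)\|^2$, so $b_N(\sigma)$ is
fixed by $G_N$. Hence $b_N$ is a homomorphism on the finite group $\Sym(N)$ and
vanishes there. It follows that $b_N(\sigma g\sigma^{-1})=\pi_N(\sigma)b_N(g)$. We
scale $b_N$ so that $\sum_{g\in\Sigma}\|b_N(g)\|^2=1$.

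Put $d_I=\sum_{g\in\Sigma_I}b_N(g)$. By symmetry, $\langle d_I,d_J\rangle$ is a
real number $c_i$ that depends only on $N$ and $i=|I\cap J|$, and
$|c_i|\le|\Sigma|$. Harmonicity gives
\[
c_2+2(N-2)c_1+\binom{N-2}{2}c_0=0.
\]
Here $c_2\ge0$, and $c_0\ge0$ by \eqref{Opp}. Therefore $c_1\le0$, and $c_0\to0$
as $N\to\infty$.

Each $g\in G_\infty$ is a word in the $\Sigma_I$, and the length of the word
bounds $\|b_N(g)\|$ for all large $N$. So an ultraproduct of the $\pi_N$ and $b_N$
gives a representation $\pi$ of $G_\infty$ and a cocycle $b$ that satisfy (a).
With $d_I$ now formed from $b$, we have $c_0=0$ and $c_1\le0$. The component of
$b$ in the invariant vectors is a homomorphism, and it is zero since $G_\infty$
is perfect. We discard the invariant vectors, and then $P_\emptyset=0$.

Since $c_0=0$, equation \eqref{Opp} shows that $\Sigma_J$ fixes $b(\Sigma_{I'})$
whenever the pairs $I'$ and $J$ are disjoint. So $b(\Sigma_{I'})\subseteq\cH_I$
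for $I'\subseteq I$. As $\cH_I$ is invariant under $G_I$, this gives (b).

The transposition $(2\,3)$ carries $d_{\{1,2\}}$ to $d_{\{1,3\}}$ and fixes
$\cH_{\{1\}}$ pointwise. So the two vectors have the same image under
$P_{\{1\}}$. Using (b) and $P_{\{1,2\}}P_{\{1,3\}}=P_{\{1\}}$, we find
\[
0\ge c_1=\langle d_{\{1,2\}},d_{\{1,3\}}\rangle=\|P_{\{1\}}d_{\{1,2\}}\|^2.
\]
This and the symmetry $(1\,2)$ give (c).
\end{proof}

\subsection{Changing the number of copies}

An \emph{arrow} is an admissible homeomorphism $f:Y_I\to Y_J$ with $I$ and $J$
finite and non-empty. It is a \emph{relabeling} if it comes from a bijection
$I\to J$. Extend an arrow $f$ to $g\in G_\infty$ and define
\[
\pi(f)=\pi(g)|_{\cH_I}:\cH_I\to\cH_J,\qquad b(f)=P_Jb(g).
\]
Any other extension is $gh$ with $h\in G_{I'}$ for some $I'$ disjoint from $I$.
Then $h$ fixes $\cH_I$ pointwise, and $P_J\pi(g)b(h)=\pi(g)P_Ib(h)=0$ by
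Proposition \ref{Limit}(b). So the definitions do not depend on $g$. On $G_2$ the
new $b$ agrees with the old.

\begin{lemma}\label{Rules}
The function $b$ vanishes on relabelings. Whenever the left sides are defined,
\[
b(ff')=b(f)+\pi(f)b(f')\qquad\text{and}\qquad b(f\sqcup f')=b(f)+b(f').
\]
\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{Limit}(a). The rule for
compositions follows by applying $P_J$ to the cocycle identity.

Let $f:Y_I\to Y_J$ and $f':Y_{I'}\to Y_{J'}$ have disjoint domains and disjoint
ranges. By the claims already proved, we may relabel so that $I\cup J$ and
$I'\cup J'$ are disjoint. Choose extensions $g\in G_L$ and $g'\in G_{L'}$, where
$L\supset I\cup J$ and $L'\supset I'\cup J'$ are finite and disjoint. Then $gg'$
extends $f\sqcup f'$, and $b(gg')=b(g)+b(g')$ because $g$ fixes $\cH_{L'}$
pointwise. Finally $P_{J\cup J'}b(g)=P_{J\cup J'}P_Lb(g)=P_Jb(g)$, and similarly
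for $g'$.
\end{proof}

\subsection{The argument}

\begin{proof}[Proof of Theorem \ref{ThmT}]
Apply Section \ref{HalfSec} with $U=Y$, with $j=1$ and with $e$ the inclusion of
$Y_{\{1\}}$. Since $P_\emptyset=0$, we have $W=\cH_{\{1\}}$, with operators $T_s$
for $s\in S$. For $\xi\in W$, let $\xi_i\in\cH_{\{i\}}$ be the copy of $\xi$
obtained by relabeling, and let $\xi_I=\sum_{i\in I}\xi_i$.

Let $m_s:Y_{\{1,2\}}\to Y_{\{1\}}$ be the arrow that is $\lambda_{s,0}$ on the
first copy of $K$ and $\lambda_{s,1}$ on the second. Then
$\pi(m_s)\xi_{\{1,2\}}=T_s\xi$. Put $\beta_s=b(m_s)\in W$.

For $s\ne t$, the arrows $m_s(m_t\sqcup m_t)$ and $m_t(m_s\sqcup m_s)$ both
assemble $K$ from the same four quarters, so they differ by a relabeling of the
domain. Lemma \ref{Rules} gives
\[
\beta_s+T_s\beta_t=\beta_t+T_t\beta_s.
\]
By Corollary \ref{Koszul}(a), there is a $\xi\in W$ with $\beta_s=(1-T_s)\xi$ for
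all $s$.

For an arrow $f:Y_I\to Y_J$, put $b'(f)=b(f)-\xi_J+\pi(f)\xi_I$. The function $b'$
obeys the rules of Lemma \ref{Rules} and vanishes on every $m_s$. Regard
$\gamma\in\Gamma$ as an arrow from $Y_{\{1\}}$ to itself. The relation
$\gamma m_s=m_{\gamma s}(\gamma\sqcup\gamma)$ gives
$b'(\gamma)=T_{\gamma s}b'(\gamma)$, so $b'(\gamma)=0$.

Every arrow is obtained from relabelings, the $m_s$ and the elements of $\Gamma$
by inverses, compositions and disjoint unions. To see this, cut the domain into a
grid of bricks on each of which the arrow has the standard form. Then pull back a
sufficiently fine grid from the range. Both resulting partitions arise by repeated
halving, and the arrow matches their bricks by elements of $\Gamma$.

Hence $b'=0$. With $\zeta=\xi_1+\xi_2$, we have $b(g)=\zeta-\pi(g)\zeta$ for all
$g\in G_2$. Now \eqref{Parts} and Proposition \ref{Limit} give the contradiction
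\[
1=\sum_{g\in\Sigma}\langle b(g),\zeta-\pi(g)\zeta\rangle
=2\Bigl\langle\sum_{g\in\Sigma}b(g),\zeta\Bigr\rangle=0.\qedhere
\]
\end{proof}

\section{Homology with unitary coefficients}\label{HomSec}

From now on $G$ is finitely generated and $\pi$ is a unitary representation of
$G$ on $\cH$. We use Section \ref{ProjSec} with $U=X$.

Let $j\ge1$, fix $e\in E_j$ and let $W=\cH_e$. The wreath product
$\Phi=\Gamma\wr\Sym(j)$ acts on $Y_{[j]}$ and on $[j]\times S$. An element
$\rho\in\Phi$ acts on $W$ as $\pi(g_\rho)$, where $g_\rho e=e\rho$, and this action
permutes the $T_x$. When $S$ is finite, let $\sgn(\rho)$ be the sign of $\rho$ as a
permutation of $[j]\times S$, and put
\[
\cV_j(\pi)=\{\xi\in W\mid T_x^*\xi=\xi\text{ for all }x,\ \
\pi(g_\rho)\xi=\sgn(\rho)\xi\text{ for all }\rho\}.
\]

\begin{thm}\label{ThmHom}
Let $k\ge1$. If $S$ is infinite, then $H_k(G,\cH)=0$. If $S$ has $n$ elements, then
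\[
H_k(G,\cH)\cong
\begin{cases}\cV_j(\pi),&k=nj,\\ 0,&n\text{ does not divide }k.\end{cases}
\]
\end{thm}

\subsection{Strategy}

We filter $\cH$ by the number of disjoint sets on which a vector depends. Property
(T) shows that term $r$ of the filtration has no homology below degree $r$. The
homology of each successive quotient is computed by a Koszul complex.

Exactness will be checked one point of $\Omega$ at a time. The linear span $\C\cB$
of $\cB$ is the algebra of locally constant functions on $\Omega$. The
\emph{stalk} $M_\omega$ of a $\C\cB$-module $M$ is its localization at the maximal
ideal of $\omega$. Taking stalks is exact and commutes with direct sums, and a
complex of $\C\cB$-modules is exact if and only if all its stalks are. For
$q\in\cB$, the stalk of $q\cH$ is $\cH_\omega$ if $q(\omega)=1$ and is zero
otherwise.

\subsection{The filtration}

Fix $\omega\in\Omega$, and let $Z(\omega)$ be the set of points of $X$ that lie in
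no good set. Call two of the other points equivalent if some good set contains
both. By the two rules for good sets, this is an equivalence relation. Its
\emph{classes} are open, and hence infinite. By the same rules and compactness, a
non-empty clopen set is good if and only if it lies in one class. Thus a clopen set
is bad exactly when it contains a \emph{witness}, by which we mean a point of
$Z(\omega)$ or a pair of points from different classes.

Let $\Omega^r$ be the set of $\omega$ at which there are $r$ disjoint bad sets. It
is open and $G$-invariant. If $\omega$ has two or more classes, then it lies in
every $\Omega^r$. Otherwise it lies in $\Omega^r$ if and only if
$|Z(\omega)|\ge r$. So
\[
\Omega_j:=\Omega^j-\Omega^{j+1}
=\{\omega\mid\omega\text{ has exactly one class and }|Z(\omega)|=j\}.
\]

Let $M^r$ be the algebraic sum of the spaces $q\cH$ over all $q\in\cB$ with support
in $\Omega^r$. These are $G$-modules with $\cH=M^0\supseteq M^1\supseteq\cdots$.
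The stalk of $M^r$ is $\cH_\omega$ on $\Omega^r$ and zero elsewhere. Since there is
a bad set if and only if $X$ is bad, $M^0/M^1$ is the space of invariant vectors.

\subsection{The deep terms}

The use of products of subgroups with disjoint supports to force vanishing is
modeled on the proof of $L^2$-invisibility by Sauer and Thumann \cite{st}.

\begin{lemma}\label{Product}
Let $\Lambda=\Lambda_1\times\dots\times\Lambda_m$ act unitarily on $\cH'$. Suppose
that each of $\Lambda_1,\dots,\Lambda_r$ has property (T) and fixes no non-zero
vector. Then $H_k(\Lambda,\cH')=0$ for $k<r$.
\end{lemma}

\begin{proof}
We induct on $r$, the case $r=0$ being empty. Let
$\Lambda'=\Lambda_2\times\dots\times\Lambda_m$. The operator $\sum(1-g)$, summed
over a finite symmetric generating set of $\Lambda_1$, is invertible on $\cH'$ and
commutes with $\Lambda'$. So it is invertible on each $H_q(\Lambda',\cH')$. Thus
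$H_p(\Lambda_1,H_q(\Lambda',\cH'))$ vanishes when $p=0$. By induction it also
vanishes when $q<r-1$. The Hochschild--Serre spectral sequence finishes the proof.
\end{proof}

\begin{prop}\label{Tail}
We have $H_k(G,M^r)=0$ for $k<r$.
\end{prop}

\begin{proof}
Consider tuples $\tau=(\phi_0,\dots,\phi_p)$ of continuous maps $\phi_i:X\to[r]$.
The \emph{fibers} of $\tau$ are the non-empty fibers of the combined map
$X\to[r]^{p+1}$. Call $\tau$ \emph{large} at $\omega$ if every non-empty subtuple
has at least $r$ bad fibers. This condition defines a projection $q_\tau\in\cB$
with support in $\Omega^r$. Let $C_p=\bigoplus_\tau q_\tau\cH$, summed over tuples
of length $p+1$. Deleting an entry of $\tau$ can only enlarge $q_\tau\cH$. So
alternating sums of inclusions give a complex
\[
\cdots\to C_1\to C_0\to M^r\to0
\]
whose maps are $G$-equivariant and $\C\cB$-linear. We claim that it is exact.

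Its stalks vanish outside $\Omega^r$. At $\omega\in\Omega^r$, the stalk is the
augmented chain complex of the large tuples, with coefficients in $\cH_\omega$.
Given finitely many large tuples, choose a witness in each bad fiber of each of
their subtuples. There is a continuous $\phi:X\to[r]$ that has $r$ bad fibers and
is constant on each chosen witness. Indeed, if $\omega$ has at most one class, the
witnesses are single points, and we need only make all $r$ fibers meet
$Z(\omega)$. If $\omega$ has two or more classes, choose $r$ further witnesses,
disjoint from each other and from the earlier ones. Let $\phi$ be $1$ on the
earlier ones and $i$ on the $i$th new one.

Each bad fiber of one of our subtuples contains a bad fiber of that subtuple with
$\phi$ adjoined. So each of the given tuples stays large when $\phi$ is placed in
front of it. Thus every cycle in the stalk bounds a cone, which proves the claim.

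The stabilizer $G_\tau$ of $\tau$ is the product of the groups $G(B)$ over the
fibers $B$ of $\tau$. Each of these has property (T) by Lemma \ref{Move}(a) and
Theorem \ref{ThmT}. The projections $p_B$ commute with $G_\tau$ and split
$q_\tau\cH$ into finitely many summands, according to which fibers are bad. On each
summand at least $r$ of the $G(B)$ fix no non-zero vector. By Lemma \ref{Product},
$H_k(G_\tau,q_\tau\cH)=0$ for $k<r$. The module $C_p$ is a direct sum of modules
induced from the $G_\tau$, so Shapiro's lemma gives $H_k(G,C_p)=0$ for $k<r$ and
all $p$. As the $C_p$ resolve $M^r$, the same holds for $M^r$.
\end{proof}

\subsection{A resolution of the quotients}

The complex below is analogous to the one used in \cite{fkps} for the homology of
groupoids built from commuting shifts.

Fix $j\ge1$. Let $L=\bigoplus_{e\in E_j}\cH_e$, and write $[e,\xi]$ for the vector
$\xi$ in summand $e$. The group $G$ acts by $g[e,\xi]=[ge,\pi(g)\xi]$, and $\Phi$
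acts by $\rho[e,\xi]=[e\rho^{-1},\xi]$. For $x\in[j]\times S$, define
\[
D_x[e,\xi]=\sum_{\eps=0,1}\,[e\lambda_{x,\eps},\,q_{e\lambda_{x,\eps}}\xi].
\]
These operators commute with each other by Lemma \ref{Meet}. They commute with $G$
and $\C\cB$, and they are permuted by $\Phi$. Let $\cK$ be their Koszul complex.
The action of $\Phi$ on $\cK$, which includes its action on the exterior algebra,
commutes with $G$ and $\C\cB$. Put $N=H_0(\cK)$.

\begin{lemma}\label{Resolve}
The complex $\cK$ is a resolution of $N$. Moreover, $H_p(\Phi,N)=0$ for $p>0$, and
$H_0(\Phi,N)\cong M^j/M^{j+1}$ as $G$-modules.
\end{lemma}

\begin{proof}
Let $E(\omega)=\{e\in E_j\mid q_e(\omega)=1\}$. Suppose that $\omega$ has one
class. Then $e\in E(\omega)$ if and only if $Z(\omega)$ misses $R(e)$ and meets
each $e(Y_{\{a\}})$. If $\omega$ has no class, then $E(\omega)$ is empty, and if it
has two or more, then $\omega\in\Omega^j$. So $q_e$ has support in $\Omega^j$. We
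also see that the projection $q_e-q_{e\lambda_{x,0}}-q_{e\lambda_{x,1}}$ vanishes
on $\Omega_j$, so it has support in $\Omega^{j+1}$. Hence $[e,\xi]\mapsto\xi$
induces a $G$-equivariant map
\[
H_0(\Phi,N)\to M^j/M^{j+1}.
\]
The claims of the lemma can now be checked on stalks.

We have $L_\omega=\bigoplus_{e\in E(\omega)}\cH_\omega$. By Lemma \ref{Meet}, at
most one of $e\lambda_{x,0}$ and $e\lambda_{x,1}$ lies in $E(\omega)$. The operator
$D_x$ carries summand $e$ identically to that summand if there is one, and to zero
otherwise.

First let $\omega\notin\Omega_j$, so that $M^j/M^{j+1}$ has zero stalk. We claim
that each $e\in E(\omega)$ is killed by some monomial in the $D_x$. If not, the
monomials carry $e$ to a directed family in $E(\omega)$ whose images shrink to $j$
points. The complements of these images are good and all contain $R(e)$. So all but
$j$ points of $X$ lie in a single class. Since $\omega\in\Omega^j$, this gives
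$\omega\in\Omega_j$, a contradiction. Thus $L_\omega[D^{-1}]=0$, and $\cK_\omega$
has no homology.

Now let $\omega\in\Omega_j$. For $e\in E(\omega)$, each set $e(Y_{\{a\}})$ contains
exactly one point $z_a$ of $Z(\omega)$. Near $e^{-1}(z_a)$, the map $e$ has the
form $\lambda_u\kappa\mapsto\lambda_w\gamma_a\kappa$. The element $\gamma_a$ and
the changes in word length
\[
\ell(a,s)=|w(\gamma_as)|-|u(s)|
\]
depend only on $e$. So $e$ determines an ordering $z$ of $Z(\omega)$, an element
$\gamma\in\Gamma^j$, and an element $\ell\in\Z^{([j]\times S)}$. Every pair
$(z,\gamma)$ occurs.

The operator $D_x$ keeps $z$ and $\gamma$ and adds $1$ to $\ell(x)$. After a
sufficiently high monomial is applied, we can take $u$ to be empty for every $a$.
Then $w$ consists of prefixes of the coordinates of $z_a$, with lengths given by
$\ell$. So two elements of $E(\omega)$ with the same $(z,\gamma,\ell)$ become equal
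under some monomial. It follows that $L_\omega[D^{-1}]$ is a direct sum of copies
of $\cH_\omega$ indexed by all triples $(z,\gamma,\ell)$, with
$\Z^{([j]\times S)}$ acting by translation on $\ell$.

This module is free over the group algebra of $\Z^{([j]\times S)}$. So $\cK_\omega$
has homology only in degree $0$, and $N_\omega$ is a sum of copies of $\cH_\omega$
indexed by the pairs $(z,\gamma)$. The group $\Phi$ acts simply transitively on
these pairs. Hence $N_\omega\cong\C\Phi\otimes\cH_\omega$, and our map to
$(M^j/M^{j+1})_\omega=\cH_\omega$ is induced by the augmentation.
\end{proof}

\subsection{The argument}

\begin{prop}\label{Quot}
Let $j\ge1$. If $S$ is infinite, then $H_*(G,M^j/M^{j+1})=0$. If $S$ has $n$
elements, then this homology is $\cV_j(\pi)$ in degree $nj$ and zero in all other
degrees.
\end{prop}

\begin{proof}
Fix $e\in E_j$. The module $L$ is induced from the trivial module $W=\cH_e$ over
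$G(R(e))$, and this group is acyclic because it is isomorphic to $G$. So
$H_0(G,L)=W$, and $H_q(G,L)=0$ for $q>0$. By Lemma \ref{Resolve}, $H_*(G,N)$ is
therefore the homology of the complex of $G$-coinvariants of $\cK$.

If $ge=e\lambda_{x,\eps}$, then
\[
[e\lambda_{x,\eps},\,q_{e\lambda_{x,\eps}}\xi]=g\,[e,\,T^*_{x,\eps}\xi].
\]
So $D_x$ induces $T_x^*$ on $W$. In the same way, $\rho$ induces $\pi(g_\rho)$.
Thus $H_*(G,N)$ is the Koszul homology described in Corollary \ref{Koszul}(b).

By Lemma \ref{Resolve}, we have $H_*(G,M^j/M^{j+1})\cong H_*(G\times\Phi,N)$. The
right side is computed by a spectral sequence with terms $H_p(\Phi,H_q(G,N))$. If
$S$ is infinite, all terms vanish. If $S$ has $n$ elements, then $\Phi$ is finite
and only the term with $p=0$ and $q=nj$ can be non-zero. Since $\Phi$ acts on the
top exterior power by $\sgn$, this term is $\cV_j(\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmHom}]
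Take $r>k$. By Proposition \ref{Tail}, $H_k(G,\cH)\cong H_k(G,\cH/M^r)$. The module
$\cH/M^r$ has a finite filtration with quotients $M^j/M^{j+1}$ for $0\le j<r$. The
quotient with $j=0$ is a trivial module, so it has homology only in degree $0$. The
others are covered by Proposition \ref{Quot}. Since $n\ge2$, no two of the degrees
$0,n,2n,\dots$ are adjacent. So the long exact sequences give the result.
\end{proof}

\section{Cohomology with unitary coefficients}\label{CohomSec}

\subsection{Non-vanishing}

\begin{lemma}\label{NonZero}
Let $S$ be finite and let $j\ge1$. If $\pi$ is the permutation representation on
$\ell^2(E_j)$, then $\cV_j(\pi)\ne0$.
\end{lemma}

\begin{proof}
The group $G(R)$ fixes $e'\in E_j$ if the image of $e'$ misses $R$, and otherwise
the orbit of $e'$ is infinite. So $W=\cH_e$ has as a basis the $\delta_{e'}$ for
which the image of $e'$ lies in that of $e$ and meets each $e(Y_{\{a\}})$. In
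particular, every $\delta_{e\rho}$ with $\rho\in\Phi$ lies in $W$ and is orthogonal
to the ranges of all the $T_x$.

Since $\|T_x/2\|<1$, we can define
\[
\xi=\prod_x(1-T_x/2)^{-1}\delta_e.
\]
From $T_x^*T_x=2$ we get $T_x^*(1-T_x/2)^{-1}=T_x^*+(1-T_x/2)^{-1}$. Also $T_x^*$
commutes with the other factors and kills $\delta_e$. So $T_x^*\xi=\xi$ for all $x$.

The vector $\xi-\delta_e$ lies in the closed span of the ranges of the $T_x$, so it
is orthogonal to every $\delta_{e\rho}$. Hence
$\sum_\rho\sgn(\rho)\pi(g_\rho)\xi$ is an element of $\cV_j(\pi)$ whose coefficient
at $\delta_e$ is $1$.
\end{proof}

\subsection{From homology to cohomology}

The passage to cohomology uses the standard ultrapower argument for Laplace
operators; see \cite[Section 2]{bs}.

\begin{thm}\label{ThmCohom}
\begin{enumerate}
\item[(a)] Let $n\ge2$ and let $\pi$ be a unitary representation of $nV$. Then
$H^k(nV,\pi)=0$ unless $n$ divides $k$, and $H^{nj}(nV,\pi)\cong\cV_j(\pi)$ for
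$j\ge1$. All these cohomology groups are Hausdorff. For each $j\ge1$ we have
$H^{nj}(nV,\ell^2(E_j))\ne0$.
\item[(b)] If $S$ is infinite and $G$ is of type $F_\infty$, then $H^k(G,\pi)=0$ for
all $k\ge1$ and all unitary representations $\pi$. This applies to the infinite
simple group $SV_F$.
\end{enumerate}
\end{thm}

\begin{proof}
In both cases $\Z$ has a resolution by free $\Z G$-modules of finite ranks $r_k$. So
$H_*(G,\cH)$ is the homology of a complex of bounded operators
$\partial_k:\cH^{r_k}\to\cH^{r_{k-1}}$, and $H^*(G,\pi)$ is the cohomology of the
adjoint complex. Put
$\Delta_k=\partial_k^*\partial_k+\partial_{k+1}\partial_{k+1}^*$.

Suppose that $H_k$ vanishes for all unitary representations of $G$. Then $\Delta_k$
is invertible. Otherwise $\Delta_k$ would have non-zero kernel in an ultrapower of
$\pi$, and a vector in this kernel is a cycle orthogonal to all boundaries. The
invertibility of $\Delta_k$ implies that $\partial_k$ and $\partial_{k+1}^*$ are
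bounded below on the orthogonal complements of their kernels. So $\partial_k$ and
$\partial_{k+1}$ have closed range.

For each $k\ge1$, Theorem \ref{ThmHom} provides this vanishing in at least one of
the degrees $k$ and $k-1$. Thus every $\partial_k$ has closed range. The cohomology
is then Hausdorff, and
\[
H^k(G,\pi)\cong\ker\Delta_k\cong H_k(G,\cH).
\]
Theorem \ref{ThmHom} and Lemma \ref{NonZero} complete the proof.
\end{proof}

\section{The scope of the theorems}

The groups $V_{k,r}$ have the Haagerup property \cite{hughes}, so none of their
infinite subgroups has property (T). Property (T) is an invariant of measure
equivalence \cite{furman}. Theorem \ref{ThmT} therefore strengthens the
non-isomorphism theorem of \cite{brin}: no $nV$ with $n\ge2$ is measure equivalent
to $V$, or to any of the groups $V^+_{k,r}$ and $T^s_{k,r}$.

For $n\ge2$, Theorem \ref{ThmCohom} identifies $n$ as the least positive degree in
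which $nV$ has unitary cohomology. This gives a proof of the theorem of Bleak and
Lanoue \cite{bl} that does not use Rubin's theorem. We do not decide whether $nV$
and $mV$ can be measure equivalent or quasi-isometric for distinct $n,m\ge2$.

Sauer and Schesler \cite{ss} point out that $nV$ cannot be sofic if it has property
(T). By Theorem \ref{ThmT}, their observation applies to $2V$.

The proof of Theorem \ref{ThmT} passes to a limit, and we have not extracted a
Kazhdan constant from it. All our arguments use orthogonality, so they say nothing
about actions on general uniformly convex Banach spaces.

\end{document}
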